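\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\easy}{easy}
\DeclareMathOperator{\hard}{hard}

\title{The Size--Depth Tradeoff for Approximate Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
A circuit computes $\eps$-approximate majority if it rejects every $n$-bit string with at most
$\eps n$ ones and accepts every string with at most $\eps n$ zeros. Ajtai showed in 1983 that
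AND/OR circuits of depth three and polynomial size can do this. The best upper and lower bounds on
the number of gates have remained polynomially far apart at every constant depth $d\ge3$.

We determine the number of gates up to polylogarithmic factors, for every fixed $\eps\in(0,1/2)$
and every $d\ge3$. It is $n^{1+1/(F_d-\lambda F_{d-2}-1)}$, where $F_d$ is the $d$th Fibonacci
number and $\lambda=\ln(1-\eps)/\ln\eps$. In particular, Ajtai's construction has the optimal
exponent at depth three, and negations do not lower the exponent at any depth. The lower bound uses
a new switching lemma for restrictions that leave a constant fraction of the variables free.
\end{abstract}

\section{Introduction}

Write $|x|$ for the number of ones in $x\in\{0,1\}^n$, and fix $\eps\in(0,1/2)$. A circuit $\mathcal C$
computes \emph{$\eps$-approximate majority}, also called promise majority, if
\[
  \mathcal C(x)=
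  \begin{cases}
    0&\text{when } |x|\le\eps n,\\
    1&\text{when } |x|\ge(1-\eps)n.
  \end{cases}
\]
Its values on the other inputs are arbitrary. Our circuits have AND and OR gates of unbounded
fan-in, with the $2n$ literals as inputs. The \emph{size} of a circuit is its number of nodes, that
is, gates and literals. We find the least size needed at each depth.

Let $F_0=0$, $F_1=1$, $F_{j+1}=F_j+F_{j-1}$ be the Fibonacci numbers, and put
\[
  \lambda=\frac{\ln(1-\eps)}{\ln\eps}\in(0,1),
  \qquad
  a_d=F_d-\lambda F_{d-2}-1 .
\]

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1/2)$ and let $c_0=10/(1-\lambda)$. For all sufficiently large $n$ and all
$3\le d\le\log n$, the least size $S$ of a circuit of depth at most $d$ that computes
$\eps$-approximate majority satisfies
\[
  n^{1+1/a_d}\,(\log n)^{-c_0}\;\le\; S\;\le\; n^{1+1/a_d}\,(\log n)^{c_0}.
\]
The upper bound is attained by a monotone circuit.
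\end{theorem}

Approximate majority is the circuit problem behind the simulation of $\mathsf{BPP}$ in the
polynomial hierarchy~\cite{Sip83,Lau83,Vio09}. Ajtai's depth-three construction~\cite{Ajt83}, with
its parameters optimized, has size $\widetilde O(n^{2+\lambda/(1-\lambda)})$. This is the case
$d=3$ of our upper bound. Building on work of Viola~\cite{Vio09}, Cook~\cite{Coo20} proved
depth-three lower bounds of $\widetilde\Omega(n^{2+\lambda})$ for monotone circuits and
$\widetilde\Omega(n^{2+\ln(1-\eps^2)/(2\ln\eps)})$ for general circuits. At larger depths, the work
of Chaudhuri and Radhakrishnan~\cite{CR96} gives the lower bound $\Omega(n^{1+1/(4^d-1)})$, and Cook
constructed circuits of depth $2k+2$ and size $\widetilde O(n^{1+1/(2^k-1)})$.

Theorem~\ref{thm:main} closes these gaps. It improves the lower bound for every constant $d\ge3$
and the upper bound for every constant $d\ge4$. For $\eps=1/3$, the exponents of $n$ are as follows.
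\begin{center}
\begin{tabular}{l|ccccc}
depth & $3$ & $4$ & $5$ & $6$ & $8$\\ \hline
earlier lower bound & $2.054$ & $1.004$ & $1.001$ & $1.0002$ & $1.00002$\\
earlier upper bound & $2.585$ & $2$ & $2$ & $1.333$ & $1.143$\\
Theorem~\ref{thm:main} & $2.585$ & $1.613$ & $1.307$ & $1.170$ & $1.059$
\end{tabular}
\end{center}
Like Ajtai's, our circuits are obtained by the probabilistic method. We do not address uniformity
or the number of wires.

\paragraph{Forcing a circuit to a constant.}
Chaudhuri and Radhakrishnan derived their bound from a statement about all circuits: one of depth
$d$ and size $S$ becomes constant once $O(S^{1-4^{-d}})$ suitably chosen variables are fixed. We
obtain the optimal exponent in this statement as well.

\begin{theorem}\label{thm:force}
Fix $d\ge2$. Every circuit of depth $d$ and size $S$ can be made constant by fixing at most
$2d\,(2S\ln S)^{1-1/F_{d+1}}$ variables. Conversely, for all large $S$ there is a monotone circuit
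of depth at most $d$ and size $O(S)$ for which $\Omega(S^{1-1/F_{d+1}}/\log S)$ variables are needed.
\end{theorem}

\paragraph{Circuits of quasilinear size.}
The constant $c_0$ does not depend on $d$, so Theorem~\ref{thm:main} also tells us the depth at which
the size becomes quasilinear. For size $n(\log n)^c$ it is necessary that
$n^{1/a_d}\le(\log n)^{c+c_0}$, and sufficient that $n^{1/a_d}\le(\log n)^{c-c_0}$. Since
$a_d=\Theta(\varphi^d)$ with $\varphi=(1+\sqrt5)/2$, the depth is determined up to an additive
constant.

\begin{corollary}
Fix $\eps\in(0,1/2)$ and $c>c_0$. The least depth of a circuit of size at most $n(\log n)^c$ for
$\eps$-approximate majority is $\log_\varphi(\log n/\log\log n)+O(1)$.
\end{corollary}

\paragraph{Notation.}
We write $\log$ for $\log_2$. Implied constants may depend on $\eps$, and
$\widetilde O,\widetilde\Omega$ hide polylogarithmic factors. The depth of a node is the largest
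number of gates on a path ending at it, so literals have depth $0$. The nodes that feed a gate are
its \emph{children}.

A \emph{restriction} is a partial assignment to the variables. A \emph{certificate} for an input $x$
of a function $f$ is a restriction that agrees with $x$ and makes $f$ constant. For $b\in\{0,1\}$, let
$C_b(f)$ be the least $k\ge0$ such that every $x\in f^{-1}(b)$ has a certificate fixing at most $k$
variables. Restricting $f$ never increases $C_b(f)$. For $p\in(0,1/2)$, the random restriction
$\rho\sim\cR_p$ treats the variables independently: each is set to $0$ with probability $p$, set to
$1$ with probability $p$, and left free otherwise. We will use that, for $d\ge3$,
\begin{equation}\label{eq:a}
  a_d=F_{d-1}-1+(1-\lambda)F_{d-2}\ge(1-\lambda)F_{d-1}.
\end{equation}

\section{Proof overview}

We ignore logarithmic factors in this section. Consider a circuit of size $sn$ whose gate types
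alternate. For the lower bound, we try to make it constant while setting at most $\eps n$ variables
to $1$ and at most $\eps n$ variables to $0$. Such a restriction extends to inputs on both sides of
the promise, so it cannot exist if the circuit is correct.

One child is enough to force an AND gate to $0$, whereas all children are needed to force it to $1$.
We call $0$ its \emph{easy} value and $1$ its \emph{hard} value. For an OR gate the roles are
reversed. We work upwards through the circuit, keeping a bound $H_j$ on the size of certificates for
the hard values at depth $j$. The argument has two parts.
\begin{enumerate}
\item \emph{The bottom two levels (Lemma~\ref{lem:bottom}).} A random restriction from $\cR_p$,
with $p$ slightly below $\eps$, followed by a few chosen assignments, gives $H_1\approx1$ and
$H_2\approx s^{1-\lambda}$.
\item \emph{The higher levels (Lemma~\ref{lem:climb}).} We can afford to force about $n/H_j$ nodes
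of depth $j$ to their hard values, and each of them makes all its parents constant. Choosing them
greedily reduces the fan-in at depth $j+1$ to $sH_j$. The easy value of a node at depth $j$ has
certificates of size $H_{j-1}$. Hence
\begin{equation}\label{eq:fib}
  H_{j+1}\approx s\,H_j\,H_{j-1}.
\end{equation}
\end{enumerate}
Finally, we force the output gate to its easy value by fixing $H_{d-1}\approx s^{a_d}$ variables. A
correct circuit must therefore have $s^{a_d}\gtrsim n$.

Simplifying a circuit level by level with deterministic restrictions is the method of~\cite{CR96}.
Greedy and random restrictions are also used at depth three in~\cite{Vio09,Coo20}. The Fibonacci
recurrence comes from accounting separately for the two values of a gate.

The dependence on $\eps$ comes from the first part. Choose $w$ with $p^w=1/s$. Only about
$ns^{1-\lambda}$ bottom gates of fan-in greater than $w$ survive the random restriction, few enough
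for the greedy step. The other bottom gates form DNFs and CNFs of width at most $w$. We need all of
these to have certificates of size about $((1-p)/p)^w\approx s^{1-\lambda}$. Since $w$ is of order
$\log n$, losing a constant factor in the base would change the exponent in
Theorem~\ref{thm:main}. Section~\ref{sec:switch} proves a switching lemma with the exact base.

The construction follows the same recurrence. Its first two levels are those of Ajtai's circuit.
As in the constructions of~\cite{CR96,Coo20}, later levels repeatedly reduce the number of incorrect
gates. Each of our levels has very few incorrect gates on one side of the promise, while on the other
side up to half of its gates may be incorrect. However, those errors are caused by the few incorrect
gates one level below, so there are few possible error patterns. A union bound over these patterns
lets every single level make progress.

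\section{Certificates under a mild random restriction}\label{sec:switch}

H\aa stad's switching lemma~\cite{Has86} for DNFs of width $k$ requires fixing all but an $O(1/k)$
fraction of the variables. Segerlind, Buss and Impagliazzo~\cite{SBI04} and Razborov~\cite{Raz15}
proved versions for restrictions that fix few variables. Lovett, Wu and Zhang~\cite{LWZ20} and
Rossman~\cite{Ros21} bounded the expected size of a decision list under such restrictions, and the
ratio $(1-p)/p$ already appears in Rossman's bound. We need this base together with an exponentially
small failure probability. Our proof is an encoding argument in the style of Razborov~\cite{Raz95}.
It uses minimality in the way Park and Pham~\cite{PP24} use their minimum fragments.

\begin{lemma}[Mild switching]\label{lem:switch}
Let $f$ be a DNF of width at most $k$, where $k\ge1$. Let $p\in(0,1/2)$ and $M=((1-p)/p)^k$. For
every integer $q\ge1$,
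\[
  \Pr_{\rho\sim\cR_p}\bigl[C_0(f|_\rho)\ge3k^2q^2M\bigr]\le2^{1-q}.
\]
The same bound holds for $C_1(f|_\rho)$ when $f$ is a CNF of width at most $k$.
\end{lemma}

\begin{proof}
The statement for CNFs follows by negation. We regard terms, restrictions and inputs as consistent
sets of literals, and say that such a set \emph{satisfies} $f$ if it contains a term of $f$. Fix an
order on the terms and an order on the literals.

A \emph{witness} for $\rho$ is a pair $(Y,Z)$ of sets of literals such that $\rho,Y,Z$ are pairwise
disjoint, their union is consistent, $|Y|=q$, and
\begin{enumerate}[label=(\alph*)]
\item $\rho\cup Z$ does not satisfy $f$;
\item $\rho\cup Z\cup\{y\}$ satisfies $f$ for every $y\in Y$.
\end{enumerate}
It is \emph{minimal} if there is no witness $(Y,Z')$ for $\rho$ with $Z'\subsetneq Z$. Let $W(\rho)$
be the number of minimal witnesses for $\rho$, and put $m=\lceil2kq^2M\rceil\le3kq^2M$.

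\paragraph{Large certificates give many witnesses.}
We claim that
\begin{equation}\label{eq:many}
  C_0(f|_\rho)\ge km\quad\Longrightarrow\quad W(\rho)\ge\frac12\binom mq .
\end{equation}
Let $x\supseteq\rho$ be an input with $f(x)=0$ that has no certificate of size less than $km$ for
$f|_\rho$. For a term $T$ consistent with $\rho$, let $D(T)$ be the set of variables on which $T$
disagrees with $x$. This is a nonempty set of at most $k$ free variables. Take a maximal collection
of such terms whose sets $D(T)$ are pairwise disjoint. Fixing the variables in the union of these
sets as in $x$ falsifies every remaining term. The collection therefore contains $m$ terms
$T_1,\dots,T_m$.

Call a $q$-element set $I\subseteq[m]$ \emph{clean} if $T_i$ has no variable in $D(T_j)$ for all
distinct $i,j\in I$. Each $T_i$ has variables in at most $k$ of the sets $D(T_j)$, so at most $km$
pairs are forbidden. A random $q$-element set contains a given pair with probability at most
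$q^2/m^2$. As $kq^2/m\le1/2$, at least half of all $q$-element sets are clean.

Fix a clean $I$, and let $U=\rho\cup\bigcup_{i\in I}T_i$. This set is consistent: if two of the terms
conflicted on a variable, one of them would disagree with $x$ there, and $I$ would not be clean. The
set $U\cap x$ does not satisfy $f$. Hence there is an inclusion-minimal $Y^*\subseteq U\setminus x$
such that $U\setminus Y^*$ does not satisfy $f$. For each $i\in I$, the set $Y^*$ must contain a
literal $y_i$ of $T_i$, and the variable of $y_i$ lies in $D(T_i)$. Put
\[
  Y=\{y_i:i\in I\},\qquad Z=U\setminus(Y^*\cup\rho).
\]
Then $\rho\cup Z=U\setminus Y^*$, so (a) holds, and (b) follows from the minimality of $Y^*$.
Shrinking $Z$ gives a minimal witness with the same $Y$. The sets $D(T_i)$ are disjoint, so $Y$
determines $I$. This proves \eqref{eq:many}.

\paragraph{There are few witnesses on average.}
Next we show that
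\begin{equation}\label{eq:few}
  \mathbb E\,W(\rho)\le(kM)^q .
\end{equation}
To a restriction $\rho$ with a minimal witness $(Y,Z)$, associate the restriction
$\tau=\rho\cup Y\cup Z$. Their probabilities under $\cR_p$ are related by
\[
  \Pr[\rho]=\Pr[\tau]\,\theta^{|Y\cup Z|},\qquad\text{where }\theta=\frac{1-2p}{p}.
\]
We fix $\tau$ and sum over the triples $(\rho,Y,Z)$ associated with it.

There are at most $k^q$ possibilities for $Y$. Indeed, suppose that a proper subset $Y'$ of $Y$ has
been identified. By (b), the set $\tau\setminus Y'$ contains a term. By (a), the first such term
includes a literal of $Y\setminus Y'$, which we can specify by its position in the term. Repeating
this $q$ times identifies $Y$.

Now fix $Y$ as well. For $y\in Y$, let $T_y$ be the first term contained in
$(\tau\setminus Y)\cup\{y\}$. It exists by (b) and contains $y$ by (a). The set
$V=\bigcup_{y\in Y}T_y$ depends only on $\tau$ and $Y$, and has at most $kq$ elements. The pair
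$(Y,Z\cap V)$ is again a witness for $\rho$, so minimality gives $Z\subseteq V$. Thus $Y\cup Z$ is a
subset of $V$, and this subset determines $Z$ and $\rho$. The triples with the given $\tau$ and $Y$
therefore contribute at most
\[
  \Pr[\tau]\sum_{A\subseteq V}\theta^{|A|}\le\Pr[\tau]\,(1+\theta)^{kq}=\Pr[\tau]\,M^q .
\]
Summing over $Y$ and $\tau$ proves \eqref{eq:few}.

\paragraph{The tail bound.}
By \eqref{eq:many}, \eqref{eq:few}, Markov's inequality and $\binom mq\ge(m/q)^q$,
\[
  \Pr\bigl[C_0(f|_\rho)\ge km\bigr]\le2\Bigl(\frac{kqM}{m}\Bigr)^q\le2^{1-q}.\qedhere
\]
\end{proof}

\begin{remark}
For fixed $p$, the base $(1-p)/p$ cannot be lowered. If $f$ has $\lfloor p^{-k}\rfloor$ terms of width
$k$ on disjoint variables, then with constant probability $\rho$ satisfies none of them and leaves
$\Omega(M)$ of them unfalsified.
\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:force}: restrictions}\label{sec:lower}

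In this section we consider a circuit of size $S$ in which no gate feeds a gate of the same type.
This loses no generality. If $h$ feeds a gate $g$ of the same type, we can connect the children of
$h$ directly to $g$ instead, which increases neither the size nor the depth.

We fix variables gradually, and all notions refer to the current restriction. A node is \emph{live}
if the function it computes is not constant. For an AND gate $g$, let $\easy(g)=C_0(g)$ and
$\hard(g)=C_1(g)$. For an OR gate, let $\easy(g)=C_1(g)$ and $\hard(g)=C_0(g)$. For a literal, both
quantities are $1$ if it is live and $0$ otherwise. They never increase as more variables are fixed.
Since gate types alternate, every gate $g$ satisfies
\begin{equation}\label{eq:easyhard}
  \easy(g)\le\max_{h\text{ child of }g}\hard(h),
  \qquad
  \hard(g)\le\sum_{h\text{ live child of }g}\easy(h).
\end{equation}

\begin{lemma}[Reducing the fan-in]\label{lem:greedy}
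Let $1\le H\le B$, and let $\cN$ be a set of at most $N$ nodes, each with $\hard(h)\le H$. By fixing
at most $2B$ more variables, we can ensure that every live gate has at most
\[
  \Delta=\frac{2NH\ln S}{B}
\]
live children in $\cN$.
\end{lemma}

\begin{proof}
Call a gate \emph{crowded} if it is live and has more than $\Delta$ live children in $\cN$. Fixing
variables creates no new crowded gates. If some gate is crowded, then by averaging there is a live
$h\in\cN$ that feeds at least a $\Delta/N$ fraction of the crowded gates.

If $h$ is a gate, we force it to its hard value by fixing at most $H$ variables. Its parents all have
the opposite type, so they become constant. If $h$ is a literal, one of its two values makes at
least half of its crowded parents constant, and we choose that value.

Either way, the number of crowded gates is multiplied by at most $1-\Delta/(2N)\le S^{-H/B}$.
Initially there are fewer than $S$ of them, so none remain after $\lceil B/H\rceil$ steps. These
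steps fix at most $B+H\le2B$ variables.
\end{proof}

The next lemma is the precise form of \eqref{eq:fib}.

\begin{lemma}[The higher levels]\label{lem:climb}
Let $i,j\ge0$, and suppose that the circuit has depth at most $j+i+1$. Suppose also that
$\hard(h)\le H$ for all nodes of depth at most $j$, and $\hard(h)\le H'$ for all nodes of depth at
most $j-1$, where $H,H'\ge1$. If $B>0$ and $t\ge\max\{1,\,2S\ln S/B\}$ satisfy
\begin{equation}\label{eq:climb}
  t^{F_{i+2}-1}\,H^{F_{i+1}}\,(H')^{F_i}\le B,
\end{equation}
then the circuit can be made constant by fixing at most $(2i+1)B$ more variables.
\end{lemma}

\begin{proof}
We use induction on $i$. Note that \eqref{eq:climb} implies $H\le B$. If $i=0$, the output node $g$
has $\easy(g)\le H$ by \eqref{eq:easyhard}. Thus it is either constant already or can be made
constant by fixing at most $B$ variables.

If $i\ge1$, apply Lemma~\ref{lem:greedy} to the set of all nodes of depth at most $j$, with $N=S$.
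After at most $2B$ assignments, every live gate of depth at most $j+1$ has at most $tH$ live
children. Each such child $h$ has $\easy(h)\le H'$ by the first inequality in \eqref{eq:easyhard}.
The second inequality then gives $\hard(g)\le tHH'$ for all nodes $g$ of depth at most $j+1$.
Replacing $(i,j,H,H')$ by $(i-1,j+1,tHH',H)$ leaves the left side of \eqref{eq:climb} unchanged, so
the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:force}]
Apply Lemma~\ref{lem:climb} with $j=0$, $i=d-1$, $H=H'=1$,
\[
  t=(2S\ln S)^{1/F_{d+1}}\qquad\text{and}\qquad B=(2S\ln S)^{1-1/F_{d+1}}.\qedhere
\]
\end{proof}

For approximate majority we may fix a constant fraction of the variables, and this gives a better
starting point. From now on, put
\[
  L=\log n,\qquad s=\frac Sn\ge2,\qquad B=\frac{\eps n}{4L^2}.
\]

\begin{lemma}[The bottom two levels]\label{lem:bottom}
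Suppose that $n$ is sufficiently large, that $s\le n^{1/(1-\lambda)}$, and that no gate of the
unrestricted circuit is constant. Then there is a restriction such that:
\begin{enumerate}[label=(\roman*)]
\item for each $b\in\{0,1\}$, at most $\eps n-\eps n/(2L)+2B$ variables are set to $b$;
\item $\hard(h)\le L^5$ for all nodes of depth at most $1$;
\item $\hard(h)\le s^{1-\lambda}L^5$ for all nodes of depth at most $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=\eps(1-1/L)$, and define the real number $w>0$ by $p^w=1/s$. Both $\ln S$ and $w$ are $O(L)$.
Since $\ln(1-p)/\ln p=\lambda+O(1/L)$, we have
\[
  M:=\Bigl(\frac{1-p}{p}\Bigr)^w=s(1-p)^w=s^{1-\ln(1-p)/\ln p}=O(s^{1-\lambda}).
\]
The \emph{width} of a node of depth at most $1$ is the number of variables it reads. Call such a node
\emph{narrow} if its width is at most $w$, and \emph{wide} otherwise. A node of width $k$ stays live
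under $\rho\sim\cR_p$ with probability at most $(1-p)^k$. For a gate $g$ of depth $2$, let $g'$ be
the gate of the same type that has only the narrow children of $g$. It is a DNF or CNF of width at
most $\lfloor w\rfloor$, and is constant if $g$ has no narrow children.

\paragraph{The random restriction.}
Consider the following events for $\rho\sim\cR_p$.
\begin{enumerate}
\item For each $b$, at most $\eps n-\eps n/(2L)$ variables are set to $b$. By Hoeffding's inequality,
this fails with probability $o(1)$.
\item Every live node of depth at most $1$ has width at most $H:=(2/p)\ln S=O(L)$. This fails with
probability at most $S(1-p)^H\le1/S$.
\item At most $2nM$ wide nodes are live. Their expected number is at most $S(1-p)^w=nM$, so this
fails with probability at most $1/2$.
\item Every gate $g$ of depth $2$ has $\hard(g')\le3w^2q^2M=O(L^4M)$, where
$q=\lceil\log S\rceil+4$. By Lemma~\ref{lem:switch}, this fails with probability at most
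$S\,2^{1-q}\le1/8$.
\end{enumerate}
Fix a restriction for which all four events hold. The second gives $\hard(h)\le H$ at depth at most
$1$, and hence (ii).

\paragraph{The surviving wide nodes.}
Apply Lemma~\ref{lem:greedy} to the live wide nodes, with $N=2nM$. It fixes at most $2B$ more
variables, so (i) holds. Afterwards every live gate has at most
\[
  \frac{4nMH\ln S}{B}=O(L^4M)
\]
live wide children. To certify the hard value of a live gate $g$ of depth $2$, it suffices to certify
that value for $g'$ and to fix one variable in each live wide child. Hence
$\hard(g)=O(L^4M)=O(s^{1-\lambda}L^4)$, which gives (iii).
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Take a circuit of depth at most $d\le L$ and size $S=sn$ for $\eps$-approximate majority, with its
constant gates removed. Since $a_d\ge1-\lambda$, we may assume that $s\le n^{1/(1-\lambda)}$. Apply
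Lemma~\ref{lem:bottom}, and consider Lemma~\ref{lem:climb} with
\[
  j=2,\qquad i=d-3,\qquad H=s^{1-\lambda}L^5,\qquad H'=L^5,\qquad t=sL^5 .
\]
This $t$ is admissible because $2S\ln S/B=O(sL^3)$. By \eqref{eq:a}, the left side of
\eqref{eq:climb} equals $s^{a_d}L^{10F_{d-1}-5}$.

Suppose that it is at most $B$. Then we can make the circuit constant, and the total number of
variables set to either value is at most
\[
  \eps n-\frac{\eps n}{2L}+2B+(2d-5)B\le\eps n .
\]
Setting all remaining variables to $0$ gives an input that must be rejected. Setting them all to $1$
gives an input that must be accepted. This is a contradiction.

Therefore $s^{a_d}L^{10F_{d-1}-5}>B\ge nL^{-5}$. By the inequality in \eqref{eq:a},
\[
  s\ge n^{1/a_d}L^{-10F_{d-1}/a_d}\ge n^{1/a_d}L^{-c_0}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:force}: constructions}

Every level of our circuits, except the output, has the same number $m\ge256$ of gates. Put
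$\ell=\log(m+1)$. The following lemma chooses the wires between two levels.

\begin{lemma}[Random wiring]\label{lem:wire}
Let $K\ge1$ be an integer, let $E\ge1$, and let $\eta\in(0,1]$ satisfy $\eta K\ge2\ell$. Let $\cD$ be
a family of at most $2^{m/2}$ subsets of $[m]$, each of size at most $m/(16K)$. Let $\cA$ be a family
of at most $2^E$ subsets of $[m]$, each of size at least $\eta m$. Then there are nonempty sets
$\Gamma_1,\dots,\Gamma_m\subseteq[m]$ such that:
\begin{enumerate}[label=(\alph*)]
\item each $D\in\cD$ meets at most $m/2$ of them;
\item each $A\in\cA$ is disjoint from fewer than $4E/(\eta K)$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Form each $\Gamma_u$ from $K$ uniform samples from $[m]$, all independent. A given $D$ meets
$\Gamma_u$ with probability at most $1/16$. It therefore violates (a) with probability at most
$2^m16^{-m/2}=2^{-m}$.

A given $A$ is disjoint from $\Gamma_u$ with probability at most $(1-\eta)^K\le2^{-\eta K}$. With
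$q=\lceil4E/(\eta K)\rceil$, it violates (b) with probability at most
$m^q2^{-\eta Kq}\le2^{-\eta Kq/2}\le2^{-2E}$. The total failure probability is at most
$2^{-m/2}+2^{-E}<1$.
\end{proof}

Let $\cX_0$ and $\cX_1$ be the sets of inputs that must be rejected and accepted, respectively. For
$b\in\{0,1\}$ and $\alpha,\beta\in(0,1]$, we call Boolean functions $g_1,\dots,g_m$ a
\emph{$(b,\alpha,\beta)$-layer} if:
\begin{enumerate}[label=(\roman*)]
\item for every $x\in\cX_b$, at most $\alpha m/(256\ell)$ indices $u$ have $g_u(x)\ne b$;
\item there is a family $\cA$ of at most $2^{\beta m/256}$ subsets of $[m]$, each of size at least
$m/2$, such that for every $x\in\cX_{1-b}$ some $A\in\cA$ has $g_u(x)=1-b$ for all $u\in A$.
\end{enumerate}
Thus $\alpha$ measures the number of errors on one side, and $\beta$ measures the number of error
patterns on the other.

\begin{lemma}[Amplifying a layer]\label{lem:amplify}
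Let $g_1,\dots,g_m$ be a $(b,\alpha,\beta)$-layer with $\beta m\ge256$, and let $i\ge0$ satisfy
\begin{equation}\label{eq:amplify}
  \alpha^{F_{i+1}}\beta^{F_i}\le\frac1m .
\end{equation}
Then some monotone circuit in $g_1,\dots,g_m$, of depth at most $i+1$ and with at most $im+1$ gates,
is $0$ on $\cX_0$ and $1$ on $\cX_1$.
\end{lemma}

\begin{proof}
We use induction on $i$. We treat $b=0$; the case $b=1$ is dual, with AND in place of OR. Let
$r=\alpha m/(256\ell)$. If $r<1$, the OR of all the $g_u$ is the required circuit. This covers $i=0$,
where $\alpha\le1/m$.

Suppose that $r\ge1$. Let $\cD$ consist of all subsets of $[m]$ of size at most $r$, so that
$|\cD|\le(m+1)^r=2^{\alpha m/256}$. Apply Lemma~\ref{lem:wire} to $\cD$ and the family $\cA$ from
(ii), with
\[
  \eta=\frac12,\qquad E=\frac{\beta m}{256},\qquad
  K=\Bigl\lfloor\frac m{16r}\Bigr\rfloor\ge\frac m{32r}\ge8\ell .
\]
Define $g'_u=\bigvee_{v\in\Gamma_u}g_v$. On an input in $\cX_1$, the number of $g'_u$ that equal $0$
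is less than
\[
  \frac{8E}{K}\le\frac{256\,rE}{m}=\beta r=\frac{\alpha\beta m}{256\ell}.
\]
On an input $x\in\cX_0$, the set $D=\{v:g_v(x)=1\}$ belongs to $\cD$. We have $g'_u(x)=0$ for all $u$
in $\{u:\Gamma_u\cap D=\varnothing\}$, a set of size at least $m/2$ that depends only on $D$.

Hence $g'_1,\dots,g'_m$ is a $(1,\alpha\beta,\alpha)$-layer, and $\alpha m\ge256$ because $r\ge1$.
Replacing $(i,\alpha,\beta)$ by $(i-1,\alpha\beta,\alpha)$ leaves the left side of
\eqref{eq:amplify} unchanged, so the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:force}]
Take $m=S$ variables, and let $\alpha=m^{-1/F_{d+1}}$ and $r=\alpha m/(256\ell)$. Let $\cX_0$ consist
of the strings with at most $r$ ones, and $\cX_1$ of those with at most $r$ zeros. The variables
themselves form a $(0,\alpha,\alpha)$-layer, where $\cA$ consists of the complements of the sets of
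size at most $r$.

Lemma~\ref{lem:amplify} with $i=d-1$ gives a monotone circuit of depth at most $d$ and size $O(m)$
that separates $\cX_0$ from $\cX_1$. A restriction of at most $r$ variables extends to inputs in both
sets, so it does not make the circuit constant.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $\cX_0=\{x:|x|\le\eps n\}$ and $\cX_1=\{x:|x|\ge(1-\eps)n\}$. With $L=\log n$ as before, put
\[
  s=\bigl\lceil n^{1/a_d}L^{2/(1-\lambda)}\bigr\rceil,\qquad m=sn .
\]
Then $\ell=O(L)$ and $s^{1-\lambda}\ge L^2$. Moreover, \eqref{eq:a} gives
\begin{equation}\label{eq:s}
  s^{a_d}\ge nL^{2F_{d-1}} .
\end{equation}

\paragraph{The first level.}
Let $w=\lceil\ln s/\ln(1/\eps)\rceil$, so that $\eps^w\le1/s$ and $(1-\eps)^w\ge s^{-\lambda}/2$. Take
$m$ AND gates, each reading $w$ variables sampled uniformly and independently.

On an input in $\cX_0$, the expected number of gates equal to $1$ is at most $n$. By the Chernoff
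bound, this number exceeds $6n$ with probability at most $2^{-6n}$. On an input in $\cX_1$, the
expected number is at least $ms^{-\lambda}/2\ge nL^2/2$. The number falls below $ms^{-\lambda}/4$
with probability at most $e^{-nL^2/16}$. By a union bound over the inputs, we can fix the gates so
that neither deviation occurs on any input.

\paragraph{The second level.}
To each input associate the set of first-level gates that equal $1$ on it. Let $\cD$ and $\cA$ be the
families of sets arising from $\cX_0$ and $\cX_1$, respectively. Each has at most $2^n$ members.
Apply Lemma~\ref{lem:wire} with
\[
  K=\lfloor s/96\rfloor,\qquad\eta=s^{-\lambda}/4,\qquad E=n .
\]
Its hypotheses hold for large $n$, since $6n\le m/(16K)$ and $\eta K\ge s^{1-\lambda}/768\ge2\ell$.

Let $g_u$ be the OR of the first-level gates in $\Gamma_u$. On every input in $\cX_1$, only
$O(n/s^{1-\lambda})=O(m/s^{2-\lambda})$ of the $g_u$ equal $0$. On each of the at most $2^n$ inputs in
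$\cX_0$, at least half of them equal $0$. For large $n$, they therefore form a
$(1,\alpha,\beta)$-layer with
\[
  \alpha=\frac{L^2}{s^{2-\lambda}}\le1,\qquad\beta=\frac{L^2}{s}\le1 .
\]

\paragraph{The remaining levels.}
We have $(2-\lambda)F_{d-2}+F_{d-3}=a_d+1$. Hence, by \eqref{eq:s},
\[
  \alpha^{F_{d-2}}\beta^{F_{d-3}}=\frac{L^{2F_{d-1}}}{s^{a_d+1}}\le\frac1{sn}=\frac1m .
\]
Lemma~\ref{lem:amplify} with $i=d-3$ now gives a monotone circuit of depth at most $d$ for
$\eps$-approximate majority. Its size is at most $2n+(d-1)m+1\le dm\le n^{1+1/a_d}L^{c_0}$.
\end{proof}

\end{document}
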